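\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\tilde{O}}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Log}{Log}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Nearly Quadratic Time Eigenvalue Approximation\\ for Arbitrary Sparse Matrices}
\author{Claude}
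\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that approximates every eigenvalue of a sparse matrix, with its multiplicity, in nearly quadratic time. For an $n\times n$ matrix with $m\ge n$ nonzero entries of short bit length and spectrum in the unit disc, it outputs $n$ numbers that match the true eigenvalues to within $\epsilon$. It uses $\Ot(mn/\epsilon^2)$ bit operations and $\Ot(m)$ space. The matrix may be non-normal or defective, and no condition number or eigenvalue gap enters the bound. In particular, this solves spectral density estimation for general sparse matrices and directed graphs. Earlier fast methods required a Hermitian or normal input.

When the spectrum is real, we compute the $k$-th eigenvalue, for any $k$, in $\Ot(mn)$ bit operations, with only polylogarithmic dependence on $1/\epsilon$. The same bound holds for eigenvalue counting and for the nuclear norm of a Hermitian matrix. The fastest earlier algorithms that we know for these problems need matrix multiplication time.

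Both results rest on a new algorithm that evaluates $|\det(zI-A)|$ to small relative error in $\Ot(mn)$ bit operations, even when $zI-A$ is exponentially ill-conditioned. It combines Kelner's recent approach to sparse linear systems with a way of extracting a determinant from single entries of the inverses of two random Toeplitz perturbations.
\end{abstract}

\section{Introduction}

How much of the spectrum of a large sparse matrix can be found without treating the matrix as dense? Dense eigensolvers use $n^2$ memory and, at best, about $n^\omega$ time, where $\omega$ is the matrix multiplication exponent \cite{BGKS}. Iterative methods exploit sparsity, but their guarantees mostly concern extreme eigenvalues.

One successful answer is to approximate the \emph{spectral density}
\[
s=\frac1n\sum_{j=1}^n\delta_{\lambda_j}
\]
of a matrix $A$ with eigenvalues $\lambda_1,\dots,\lambda_n$. For Hermitian $A$ with $\|A\|_2\le1$, Braverman, Krishnan, and Musco \cite{BKM} and Chen, Trogdon, and Ubaru \cite{CTU} showed that $\poly(1/\epsilon)$ matrix-vector products give error $\epsilon$ in the Wasserstein-1 distance $W_1$. This year, Musco, Musco, Shah, Urschel, and West \cite{MMSUW} extended the result to normal matrices and proved that $\Theta(1/\epsilon)$ products is the right number for large $n$.

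These methods have two basic limits. The first is \emph{normality}. Most directed graphs and non-reversible Markov chains give non-normal matrices, whose spectra can be extremely sensitive. The $n\times n$ shift matrix has all of its eigenvalues at $0$, and changing one corner entry to $2^{-n}$ moves all of them to the circle of radius $1/2$. So even a backward stable eigensolver may need $\Omega(n)$ bits of precision to get the spectral density to constant accuracy.

The second limit is \emph{resolution}. A $W_1$ guarantee controls the average eigenvalue, and the cost grows polynomially in $1/\epsilon$. It does not give the exact number of eigenvalues in an interval, or the median eigenvalue to high precision.

We show that both limits can be overcome in nearly quadratic time and nearly linear space. Because precision is the central difficulty, we count bit operations throughout.

\subsection{Our contributions}

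Rounding can change the spectrum of a non-normal matrix completely, so the input must be specified exactly. Call $A$ a \emph{$\beta$-bit matrix} if it is given as $A=D^{-1}B$, where $B$ has entries in $\Z[i]$, $D$ is a diagonal matrix of positive integers, and all entries of $B$ and $D$ have absolute value at most $2^\beta$. This covers fixed-point matrices and, with $\beta=O(\log n)$, the random walk matrix of any unweighted directed graph. Let $m=n+\nnz(A)$. We assume that the eigenvalues lie in the closed unit disc, which can be arranged by scaling. The notation $\Ot(\cdot)$ hides factors polynomial in $\beta$, $\log n$, $\log(1/\epsilon)$ and $\log(1/\delta)$, where $\epsilon,\delta\in(0,1/2)$ are the accuracy and the failure probability.

\begin{theorem}[All eigenvalues of an arbitrary matrix]\label{thm:all}
Let $A$ be a $\beta$-bit matrix with eigenvalues $\lambda_1,\dots,\lambda_n$ in the unit disc, listed with algebraic multiplicity. Let $K=O(1/\epsilon^2)$ be the least number of discs of radius $\epsilon$ that cover them. There is an algorithm that, with probability at least $1-\delta$, uses $\Ot(mnK)$ bit operations and $\Ot(m)$ bits of space and outputs $\tilde\lambda_1,\dots,\tilde\lambda_n$ such that, for some permutation $\sigma$,
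\[
|\lambda_j-\tilde\lambda_{\sigma(j)}|\le\epsilon\qquad\text{for every }j .
\]
\end{theorem}

The algorithm does not need to know $K$. Its guarantee is a \emph{forward} error bound, meaning that the $\lambda_j$ are the exact eigenvalues of $A$. The uniform distribution on the output is within $\epsilon$ of $s$ in $W_1$. The output also gives the exact number of eigenvalues in any region whose boundary is more than $\epsilon$ from the spectrum.

\subsubsection{Individual eigenvalues to high accuracy}

For a single eigenvalue, the dependence on $1/\epsilon$ becomes polylogarithmic. When the spectrum is real, that eigenvalue can be chosen by its index.

\begin{theorem}[Real spectra]\label{thm:real}
Let $A$ be a $\beta$-bit matrix with real eigenvalues $-1\le\lambda_1\le\dots\le\lambda_n\le1$. Each of the following can be computed with probability at least $1-\delta$, in $\Ot(mn)$ bit operations and $\Ot(m)$ space:
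\begin{enumerate}
\item[(a)] for a given $x\in[-2,2]$, the sum $\sum_j|\lambda_j-x|$ to within $\epsilon$;
\item[(b)] for a given $x\in[-2,1]$, an integer between $\#\{j:\lambda_j\le x\}$ and $\#\{j:\lambda_j\le x+\epsilon\}$;
\item[(c)] for a given $k\in\{1,\dots,n\}$, the eigenvalue $\lambda_k$ to within $\epsilon$.
\end{enumerate}
\end{theorem}

A Hermitian matrix of norm at most $1$ can safely be rounded to $O(\log(n/\epsilon))$ bits, so Theorem~\ref{thm:real} covers all such matrices. Applied to $\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$, it gives any singular value of $A$, and the nuclear norm of $A$, to inverse polynomial accuracy in $\Ot(mn)$ time. For complex spectra we prove the following.

\begin{theorem}[One eigenvalue, and stability]\label{thm:one}
Let $A$ be as in Theorem~\ref{thm:all}. With probability at least $1-\delta$, we can find a point within $\epsilon$ of some eigenvalue in $\Ot(mn)$ bit operations, and we can compute $\max_j|\lambda_j|$ and $\max_j\Re\lambda_j$ to within $\epsilon$ in $\Ot(mn/\epsilon)$ bit operations.
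\end{theorem}

\subsubsection{Determinants without a condition number}

Where the Hermitian algorithms use polynomial moments, we use the \emph{logarithmic potential}
\[
u(z)=\ln|\det(zI-A)|=\sum_{j=1}^n\ln|z-\lambda_j| .
\]
The smallest singular value of $zI-A$ can be $2^{-\Omega(n)}$ even when $z$ is far from the spectrum. So we may not perturb $A$, and even a factor of $\log\kappa(zI-A)$ in the running time is too costly. We may, however, perturb $z$. For a suitable dyadic $z$, the matrix $zI-A$ becomes the identity modulo $2$ once denominators are cleared. Kelner \cite{Kelner} recently used this observation to solve sparse linear systems in nearly quadratic time. Our main technical result is that the determinant of such a matrix can be approximated as quickly.

\begin{theorem}[Sparse determinants]\label{thm:det}
Let $M$ be an $n\times n$ integer matrix with $M\equiv I\pmod 2$. Suppose it has $m$ nonzero entries, each of absolute value at most $2^\beta$. With probability at least $1-\delta$, we can compute $\ln|\det M|$ to within $\epsilon$ in $\Ot(mn)$ bit operations and $\Ot(m)$ space.
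\end{theorem}

The proof has two ingredients. The first is that an integer matrix cannot have many tiny singular values. Since $|\det M|\ge1$, its $k$-th smallest singular value is at least $2^{-\Ot(n/k)}$. Using random low-rank updates, we write $|\det M|^{-2}$ as a product of $O(\log n)$ determinants. Each belongs to an implicit rational matrix $S$ whose dimension $r$ and log condition number $d$ satisfy $rd=\Ot(n)$.

The second ingredient computes $\det S$ without forming $S$. We add a small random Toeplitz matrix to a multiple of $S$ and compute one entry of the inverse exactly. Its denominator equals the determinant of the perturbed matrix times an unknown integer $\Delta$, up to a small factor. The integer $\Delta$ can have $\Omega(n)$ bits, but \emph{it does not depend on the perturbation}. We therefore repeat the computation with a perturbation so large that the determinant is approximately known in advance, and divide. The small factors are then recovered from a congruence.

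\begin{remark}
Under the $k$-cycle hypothesis, the exponent in Theorem~\ref{thm:det} is optimal for $m=O(n)$; see Appendix~\ref{app:lower}. We claim no lower bound for the other theorems. If all $n$ eigenvalues are wanted to inverse polynomial accuracy, then $K$ can equal $n$ and Theorem~\ref{thm:all} does not beat dense methods. We have not optimized logarithmic factors or implemented the algorithms.
\end{remark}

\subsection{Related work}

For undirected graphs, $W_1$ estimates are available in sublinear time. The known bounds are $2^{O(1/\epsilon)}$ \cite{CKSV} and $n\poly(1/\epsilon)$ \cite{BKM,JKMSS}, and the first is optimal among bounds independent of $n$ \cite{LLY}. For Hermitian matrices, applying polynomial filters to all $n$ coordinate vectors locates every eigenvalue in $\Ot(mn/\epsilon)$ time. So the main content of Theorem~\ref{thm:all} is the non-normal case, and that of Theorem~\ref{thm:real} is the exponentially better dependence on $\epsilon$.

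\paragraph{Bit complexity of eigenvalue problems.}
Banks, Garza-Vargas, Kulkarni, and Srivastava \cite{BGKS} diagonalize any matrix with small \emph{backward} error in nearly matrix multiplication time. For Hermitian inputs this gives forward error as well, and it is the best earlier bound we know for Theorem~\ref{thm:real} at inverse polynomial accuracy. For general inputs, forward error has been obtained through the exact characteristic polynomial or a normal form \cite{KV,DKRS}. For example, Kaltofen and Villard compute the characteristic polynomial in $O(n^{2.7})$ bit operations. For sparse linear systems, Peng and Vempala \cite{PV} first went below $n^\omega$, and Kelner \cite{Kelner} reached $\Ot(mn\log(\kappa/\epsilon))$. Kelner's paper is the closest to ours in technique. Fact~\ref{fact:lift} below is his use of Dixon's lifting \cite{Dixon}.

\paragraph{Determinants.}
The idea of reading most of a determinant from the denominator of a solution goes back to Pan \cite{Pan88} and to Abbott, Bronstein, and Mulders \cite{ABM}. Eberly, Giesbrecht, and Villard \cite{EGV} use random low-rank perturbations to find the remaining invariant factors. The known exact algorithms for sparse integer matrices take superquadratic time \cite{EGGSV}. Trading dimension against precision is central to Storjohann's dense determinant algorithm \cite{Storjohann}, and Pan et al.\ \cite{PanSchur} use low-rank updates to improve conditioning in determinant computations. Our new step is the cancellation of $\Delta$ between two Toeplitz perturbations, which avoids computing the Smith form.

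\paragraph{Roots from evaluations.}
Subdivision with numerical contour integrals is an established way to find roots of a polynomial given by an evaluation oracle; see Imbach and Pan \cite{IP}. Section~\ref{sec:recover} follows this approach. We give a full proof because we have only the modulus of the polynomial, and because the spectrum may leave no room for contours that stay well away from it. The last step there is a form of the tree rounding used in capacitated clustering \cite{CHK}.

\subsection{Paper Roadmap}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:recover} shows that a small number of approximate values of $u$ determine all the eigenvalues. Section~\ref{sec:det} shows how to compute these values, and proves Theorems~\ref{thm:det}, \ref{thm:all} and~\ref{thm:one}. Section~\ref{sec:real} proves Theorem~\ref{thm:real}. The appendices contain a quadrature calculation and the conditional lower bound.

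\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean and spectral norms. Memory has random access at logarithmic cost.

\begin{definition}\label{def:query}
A \emph{$b$-bit potential query} specifies a point $z$ with $|z|\le2^b$. If $|z-\lambda_j|\ge2^{-b}$ for all $j$, the answer must be within $2^{-b}$ of $u(z)$. Otherwise it may be arbitrary.
\end{definition}

Our query points are given by elementary functions, so their first $t$ bits can be computed in $\poly(b,t)$ time. Whenever $b$ appears, $\Ot(\cdot)$ also hides factors polynomial in $b$.

\paragraph{Congruences.}
A rational number whose denominator is coprime to $R$ has a well-defined residue modulo $R$. We use congruences and divisibility for rationals in this sense. A matrix congruent to $I$ modulo $2$ is nonsingular, and so are its principal submatrices.

\begin{fact}[Rational reconstruction, see {\cite[Section 5.10]{GG}}]\label{fact:rr}
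Let $a,a'$ be integers with $|a|,|a'|\le\Gamma$, and let $R>2\Gamma^2$ be coprime to $a'$. Given $a/a'\bmod R$, the extended Euclidean algorithm finds $a/a'$ in lowest terms in $O(\log^2R)$ bit operations and $O(\log R)$ space.
\end{fact}

\paragraph{Subspace embeddings.}
We need only the following weak form of the sparse embedding theorem, rescaled to have integer entries.

\begin{fact}[\cite{NN}]\label{fact:ose}
For $k\le n$ and $\delta\in(0,1/2)$, one can sample in $\Ot(n)$ time a matrix $\Omega\in\{0,\pm1\}^{r\times n}$ with $r=k\poly(\log(k/\delta))$ rows and $\poly(\log(k/\delta))$ nonzeros per column, with the following property. For each fixed $k$-dimensional subspace of $\R^n$, with probability at least $1-\delta$, all $x$ in the subspace satisfy $\|\Omega x\|\ge\|x\|/2$.
\end{fact}

\section{Eigenvalues from the Logarithmic Potential}\label{sec:recover}

In this section we assume access to potential queries. The first step is to compute a histogram of the spectrum in which each eigenvalue may split its mass among nearby bins.

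\begin{definition}
A \emph{soft histogram at scale $\rho$} is a function $w=\sum_{j=1}^np_j$ on the lattice $\rho\Z[i]$, where each $p_j$ is a probability distribution on the lattice points within distance $\rho$ of $\lambda_j$.
\end{definition}

\begin{lemma}\label{lem:hist}
Let $\rho\in(0,1]$ and $\tau\in(0,1/100]$. After a random choice that succeeds with probability at least $1-\tau$, there is a soft histogram $w$ at scale $\rho$ with the following property. For any lattice point $x$ with $|x|\le 6$, we can compute $\tilde w(x)$ with $|\tilde w(x)-w(x)|\le\tau$, using $O(\log^5(n/\tau))$ potential queries with $b=O(\log\frac{n}{\tau\rho})$, and $\poly(b)$ further time.
\end{lemma}

The number of eigenvalues in a square is the total change in the argument of $\det(zI-A)$ along its sides, divided by $2\pi$. The next fact, proved in Appendix~\ref{app:flux}, expresses a change in argument through values of the modulus.

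\begin{fact}\label{fact:flux}
Let $N\ge2$ and $\zeta_l=e^{i\pi l/N}$ for $0\le l<2N$. There are explicit real weights $\alpha_l$ with $\sum_l\alpha_l=0$ and $\sum_l|\alpha_l|\le3$ such that the following holds. If $|\mu|\ge2$, then $\sum_l\alpha_l\ln|\zeta_l-\mu|$ is within $8\cdot2^{-N}$ of the change in $\arg(\zeta-\mu)$ as $\zeta$ moves along the segment from $-1/2$ to $1/2$.
\end{fact}

This rule can be badly wrong for eigenvalues close to a side. But such an error only moves mass between adjacent squares, and smoothing will remove any negative mass that it creates.

\begin{proof}[Proof of Lemma~\ref{lem:hist}]
Let $N=\lceil C_0\ln(n/\tau)\rceil$ for a large constant $C_0$. Let $\Theta$ be the least power of two with $\Theta\ge4Nn/\tau$, and put
\[
L=\lceil51\ln(2\Theta)\rceil=O(N),\qquad h=\frac{\rho}{16NL}.
\]
Choose $\xi$ uniformly from $\{0,h/\Theta,\dots,(\Theta-1)h/\Theta\}$. Tile the plane by squares of side $h$ centered at the points of $\xi+h\Z[i]$, and identify each square with its center.

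\emph{Signed counts.} For a side $e$ with midpoint $o$, let $v=1$ if $e$ is horizontal and $v=i$ if it is vertical. Call the points $o+hv\zeta_l$ the nodes of $e$, and define
\[
\phi_e(\lambda)=\sum_l\alpha_l\ln|o+hv\zeta_l-\lambda| .
\]
Since $\sum_l\alpha_l=0$, dividing all the distances by $h$ does not change $\phi_e$. So Fact~\ref{fact:flux} applies whenever $|\lambda-o|\ge2h$. For a square $c$, let
\[
\kappa_j(c)=\frac1{2\pi}\sum_{e\text{ a side of }c}\pm\phi_e(\lambda_j),
\]
with the plus sign when $v$ is the counterclockwise direction around $c$. A side shared by two squares has opposite signs in them. The sum $\sum_j\kappa_j(c)$ is a known linear combination of $8N$ values of $u$.

The nodes form $4N$ translates of $\xi+h\Z[i]$. For each translate and each $j$, at most one value of $\xi$ puts a node at distance less than $h/(2\Theta)$ from $\lambda_j$. So with probability at least $1-\tau$, every node is at least $h/(2\Theta)$ from every eigenvalue. Assume this from now on.

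Fix $j$, and consider the $5\times5$ block of squares centered at a square containing $\lambda_j$. We make three observations.
\begin{itemize}
\item If $c$ is outside the block, its four midpoints are at least $2h$ from $\lambda_j$, and the true changes in argument sum to $0$. Hence $|\kappa_j(c)|\le6\cdot2^{-N}$.
\item In the sum of $\kappa_j$ over the block, only the $20$ outer sides remain. Their midpoints are at least $2h$ from $\lambda_j$, and the true changes in argument sum to $2\pi$. Hence the sum is within $26\cdot2^{-N}$ of $1$.
\item Every node of the block is at distance between $h/(2\Theta)$ and $5h$ from $\lambda_j$. Hence $|\phi_e(\lambda_j)|\le3\ln(2\Theta)$ and $|\kappa_j(c)|\le2\ln(2\Theta)$ in the block.
\end{itemize}
Set $\kappa_j$ to zero outside the block and adjust its central value so that the total is $1$. The resulting function $\kappa_j'$ is supported within distance $4h$ of $\lambda_j$, and
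\begin{equation}\label{eq:kappa}
\sum_c\kappa'_j(c)=1,\qquad\sum_c|\kappa'_j(c)|\le L,\qquad\sup_c|\kappa_j(c)-\kappa_j'(c)|\le26\cdot2^{-N}.
\end{equation}

\emph{Smoothing.} For $x\in\rho\Z[i]$ define
\[
\psi_x(z)=\frac{e^{-N|z-x|/\rho}}{\sum_{x'\in\rho\Z[i]}e^{-N|z-x'|/\rho}} .
\]
These functions sum to $1$, and $\ln\psi_x$ is $(2N/\rho)$-Lipschitz. The denominator is at least $e^{-N/\sqrt2}$, so for every $z$,
\begin{equation}\label{eq:tail}
\sum_{x:\,|x-z|>\rho}\psi_x(z)=O(e^{-N/4}).
\end{equation}
Let $p_j'(x)=\sum_c\psi_x(c)\kappa'_j(c)$. Then $\sum_xp_j'(x)=1$. On the support of $\kappa_j'$ we have
\[
\left|\frac{\psi_x(c)}{\psi_x(\lambda_j)}-1\right|\le e^{8Nh/\rho}-1\le\frac1L .
\]
With \eqref{eq:kappa}, this gives $0\le p_j'(x)\le2\psi_x(\lambda_j)$. So $p_j'$ is a probability distribution. By \eqref{eq:tail}, it has mass $O(e^{-N/4})$ farther than $\rho$ from $\lambda_j$. Move that mass to a lattice point nearest to $\lambda_j$ and call the result $p_j$. Then $w=\sum_jp_j$ is a soft histogram.

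\emph{Computation.} Consider the sum
\[
\sum_{c:\,|c-x|\le\rho}\psi_x(c)\sum_j\kappa_j(c),
\]
which runs over $O(N^4)$ squares. By \eqref{eq:kappa} and \eqref{eq:tail}, it differs from $w(x)$ by $O(nN^42^{-N}+nLe^{-N/4})$. This is at most $\tau/2$ when $C_0$ is large. The sum is a combination, with bounded coefficients, of $O(N^5)$ values of $u$ at nodes. So queries with $b=O(\log\frac n{\tau\rho})$ evaluate it to within $\tau/2$.
\end{proof}

\subsection{Recovery Algorithm}

Algorithm~\ref{alg:recover} refines the histogram only near the spectrum, and then rounds its masses to integers.

\begin{algorithm}[h]
\caption{Eigenvalues from Potential Queries}\label{alg:recover}
\begin{algorithmic}[1]
\Require Potential queries for $A$, and parameters $\epsilon,\delta$.
\Ensure A list of $n$ approximate eigenvalues.
\State Set $t=\lceil\log_2(21/\epsilon)\rceil$, $\tau=\delta/(5000n^2(t+1))$, $\eta=1/(10n)$ and $\mathcal A=\{0\}$.
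\For{$\rho=1,1/2,\dots,2^{-t}$}
\State Let $\mathcal X$ be the set of points of $\rho\Z[i]$ within $3\rho$ of $\mathcal A$.
\State Compute $\tilde w$ on $\mathcal X$ by Lemma~\ref{lem:hist}, with one random choice for this scale.
\State Set $\mathcal A\gets\{x\in\mathcal X:\tilde w(x)\ge1/10\}$.\label{line:active}
\EndFor
\State With $\rho=2^{-t}$, pick a maximal set of \emph{centers} in $\mathcal A$ at pairwise distance more than $4\rho$.
\State Assign each $x\in\mathcal X$ to a nearest center.
\State Join centers at distance at most $14\rho$, and take a rooted spanning tree of each component.
\State For each center $c$, let $\tilde S(c)$ be the sum of $\tilde w$ over the points assigned to its subtree.
\State Set $I(c)=\lfloor\tilde S(c)+\eta\rfloor$. Output $n_c=I(c)-\sum_{c'\text{ child of }c}I(c')$ copies of $c$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:recover}
With probability at least $1-\delta/2$, Algorithm~\ref{alg:recover} makes $\Ot(K)$ potential queries with $b=O(\log\frac n{\epsilon\delta})$, takes $\Ot(nK)$ further time and $\Ot(n)$ space, and outputs a list satisfying the guarantee of Theorem~\ref{thm:all}.
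\end{lemma}

\begin{proof}
Assume that all $t+1$ random choices succeed. At the start of the round at scale $\rho$, suppose that every eigenvalue is within $2\rho$ of $\mathcal A$. This holds initially. Then $\mathcal X$ contains the support of $w$. Each $p_j$ is supported on at most $9$ points, so one of them has $\tilde w\ge1/9-\tau\ge1/10$. Conversely, $\tilde w(x)\ge1/10$ implies $w(x)>0$. So after Line~\ref{line:active}, every eigenvalue is within $\rho$ of $\mathcal A$, and every point of $\mathcal A$ is within $\rho$ of an eigenvalue. This restores the supposition for the next round. Since $\rho\ge\epsilon/42$, it also shows that $|\mathcal A|=O(K)$. The resource bounds follow, as $K\le n$.

Now consider the last scale. We have $|\mathcal X|\le49\cdot9n$, so $\sum_{x\in\mathcal X}|\tilde w(x)-w(x)|\le\eta$. Move the mass $p_j(x)$ to the center to which $x$ is assigned, and let $W(c)$ be the total mass at $c$. We need two properties.

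First, $W(c)\ge1$. Indeed, some $\lambda_j$ is within $\rho$ of $c$. The support of $p_j$ is then within $2\rho$ of $c$, so all of it is assigned to $c$. In particular, there are at most $n$ centers.

Second, the mass of $\lambda_j$ lies on centers within $7\rho$ of $\lambda_j$. This is because some center is within $5\rho$ of $\lambda_j$, and hence within $6\rho$ of each point in the support of $p_j$. So the mass of $\lambda_j$ lies in one component, and each component has integer total mass.

Let $S(c)$ be the sum of $W$ over the subtree of $c$, and let $f(c)=S(c)-I(c)$. Then $-2\eta\le f(c)<1$, and $f=0$ at the roots. Also
\[
n_c=W(c)-f(c)+\sum_{c'\text{ child of }c}f(c'),\qquad\sum_cn_c=n .
\]
Let each non-root center $c$ pass $\max(f(c),0)$ of its original mass to its parent, which is possible since $W(c)\ge1$. The mass of $\lambda_j$ is now within $21\rho\le\epsilon$ of $\lambda_j$. The new masses $W'(c)\ge0$ satisfy
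\[
\sum_c|W'(c)-n_c|\le4\eta n<1 .
\]
In particular, the integers $n_c$ are nonnegative. For any set $J$ of indices, the centers within $\epsilon$ of $\{\lambda_j:j\in J\}$ hold mass at least $|J|$. So their multiplicities $n_c$ sum to more than $|J|-1$, and hence to at least $|J|$. Hall's theorem gives the permutation $\sigma$.
\end{proof}

\section{Efficient Potential Approximation}\label{sec:det}

We now prove Theorem~\ref{thm:det} and use it to answer potential queries. Call an integer matrix \emph{fast} if its dimensions are $\Ot(n)$, its entries have $\Ot(1)$ bits, and we can multiply it by a vector of $\Ot(1)$-bit integers in $\Ot(m)$ time and space. Toeplitz matrices with such dimensions and entries are fast, by fast polynomial multiplication.

\subsection{One Entry of an Inverse}

We use Dixon's lifting as in \cite{Kelner}, keeping track of the size of each row separately.

\begin{fact}\label{fact:lift}
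Let $Z\equiv I\pmod2$ be an integer matrix whose $i$-th row has $\ell_1$ norm at most $2^{h_i}$, for integers $h_i\ge1$. Let $h=\sum_ih_i$. Any given entry of $Z^{-1}$ can be computed in lowest terms using $2h+2$ products of $Z$ with $0/1$ vectors, $\Ot(h^2)$ further time, and $\Ot(h)$ further space.
\end{fact}

\begin{proof}
Let $y_0$ be the coordinate vector for the desired column. Let $x_t=y_t\bmod2$ and $y_{t+1}=(y_t-Zx_t)/2$. Each $y_t$ is an integer vector whose $i$-th entry has absolute value at most $2^{h_i}$. By telescoping, $\sum_{t<2h+2}2^tx_t\equiv Z^{-1}y_0\pmod{2^{2h+2}}$. We store only the desired coordinate of this sum. By Cramer's rule and Hadamard's inequality, the desired entry has numerator and denominator at most $2^h$ in absolute value. Now apply Fact~\ref{fact:rr}.
\end{proof}

For a nonsingular rational $r\times r$ matrix $F$, let $\den(F)$ be the positive denominator of $(F^{-1})_{rr}$ in lowest terms. For a rational $r\times r$ matrix $C$, let $\Delta(C)$ be the index in $\Z^r$ of the lattice
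\[
\mathcal L(C)=\{x\in\Z^r:Cx\in\Z^r\}.
\]
Adding an integer matrix to $C$ does not change $\Delta(C)$. The next lemma says that, after a random Toeplitz perturbation, one denominator is nearly $\Delta(C)$ times the determinant.

\begin{lemma}\label{lem:toeplitz}
Let $\Xi\ge\max(r,1000)$ be an integer. Let $C\equiv I\pmod2$ be a rational $r\times r$ matrix whose entries have absolute value at most $2^\Xi$ and a common odd denominator $D_0\le2^\Xi$. Let $R$ be a power of two with $2\le R\le2^\Xi$, and let $H$ be the least power of two with $H\ge4\Xi^{16}$. Let $T_{ij}=t_{j-i}$, where $t_{1-r},\dots,t_{r-1}$ are independent and uniform in $\{0,\dots,H-1\}$. Then $F=C+RT$ satisfies
\[
\Delta(C)\det F=g\cdot\den(F)
\]
for an odd integer $g$, and $\ln|g|\le3000\ln^2\Xi$ with probability at least $0.9$.
\end{lemma}

\begin{proof}
Let the columns of $G$ be a basis of $\mathcal L(C)$, with $\det G=\Delta(C)$. Since $D_0\Z^r\subseteq\mathcal L(C)$, the number $\Delta(C)$ divides $D_0^r$. The matrix $FG=CG+RTG$ is integral, and $\Phi:=\det(FG)=\Delta(C)\det F$ is odd. Since $\Phi F^{-1}=G\cdot\Phi(FG)^{-1}$ is integral, $\den(F)$ divides $\Phi$. So $g=\Phi/\den(F)$ is an odd integer.

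We first record a hashing property. Let $p$ be an odd prime and $a\ge1$, and let $x\in\Z^r$ be nonzero modulo $p$. If the $t_k$ were exactly uniform modulo $p^a$, we would have
\begin{equation}\label{eq:hash}
\Pr[FGx\equiv0\bmod p^a]\le p^{-ar}.
\end{equation}
To see this, let $y=Gx$. Suppose $y\equiv0\pmod p$. Then $Cy\not\equiv0\pmod p$, since otherwise $y/p\in\mathcal L(C)$ and $x/p$ would be integral. So the probability is $0$. Otherwise, let $j$ be the last index with $y_j\not\equiv0\pmod p$. Modulo $p$, the highest variable in $(Ty)_i$ is $t_{j-i}$, and these variables are distinct for distinct $i$. So the linear map $t\mapsto Ty$ is onto modulo $p$, and hence onto modulo $p^a$. Thus $RTy$ is uniform, which proves \eqref{eq:hash}.

Let $P=\Xi^5$. Under the actual distribution, each $t_k$ lies in a given residue class modulo $\nu$ with probability at most $1/\nu+1/H$. For $\nu>P$ this is at most $2/P$. We bound $g$ by splitting the odd primes into three classes.

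\emph{Primes $p\le P$.} The group $\mathcal G=\{y\in(\Q/\Z)^r:FGy=0\}$ has order $|\Phi|$. Its elements of order exactly $p^a$ correspond to the vectors $x$ modulo $p^a$ that are nonzero modulo $p$ and satisfy $FGx\equiv0\pmod{p^a}$. If $p^a\le P^3$, then each value of $t$ modulo $p^a$ has at most $(1+p^a/H)^{2r-1}\le2$ times its uniform probability. By \eqref{eq:hash}, the expected number of elements of order $p^a$ is then at most $2$.

Let $a_p$ be least with $p^{a_p}>P^2$, so that $p^{a_p}\le P^3$. If $\mathcal G$ has one element of order $p^{a_p}$, it has at least $P^2/2$ of them. By Markov's inequality and a union bound, this happens for some $p\le P$ with probability at most $4/P$. Otherwise, for each such $p$, the largest power of $p$ dividing $\Phi$ equals $Y_p$, the number of elements of $\mathcal G$ whose order divides $p^{a_p}$.

The variable $Y_p$ is always a power of $p$, so $\ln Y_p\le(Y_p-1)\ln p/(p-1)$. Since $\E[Y_p-1]\le2a_p$,
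\[
\E\sum_{3\le p\le P}\ln Y_p\le\sum_{3\le p\le P}\frac{6\ln P}{p-1}\le6\ln^2P .
\]
So with probability at least $0.95-4/P$, these primes contribute at most $120\ln^2P=3000\ln^2\Xi$ to $\ln|\Phi|$, and hence to $\ln|g|$.

\emph{Primes $p>P$ dividing $D_0$.} There are at most $\Xi$ of these. By \eqref{eq:hash}, for uniform $t$ modulo $p$, the expected number of nonzero kernel vectors of $FG$ modulo $p$ is less than $1$. So $\Phi$ is a nonzero polynomial in $t$ modulo $p$, of degree at most $r$. By the Schwartz--Zippel lemma, $p$ divides $\Phi$ with probability at most $2r/P$. So except with probability $2\Xi^2/P$, none of these primes divides $g$.

\emph{Primes $p>P$ not dividing $D_0$.} Call these primes large. There are infinitely many, so we reveal the variables gradually, in order of increasing $|k|$. Let $\pi_{i,j}$ be the principal minor of $F$ on the indices $i,\dots,j$, with an empty minor equal to $1$. It is nonzero and depends only on the $t_k$ with $|k|\le j-i$. Its numerator has absolute value at most $(r2^{2\Xi}(1+H))^r\le2^{3\Xi^2}$, so it has at most $3\Xi^2$ prime divisors.

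Say that the interval $[i,j]$ is \emph{good} if no large prime divides both $\pi_{i,j}$ and $\pi_{i,j-1}\pi_{i+1,j}$. Intervals with $i=j$ are good. Let $j-i=k\ge1$, and condition on values of $t_{1-k},\dots,t_{k-1}$ for which all shorter intervals are good. The Desnanot--Jacobi identity states that
\begin{equation}\label{eq:dj}
\pi_{i,j}\,\pi_{i+1,j-1}=\pi_{i,j-1}\,\pi_{i+1,j}-\pi^+\pi^- .
\end{equation}
Here $\pi^+$ is the minor with rows $i,\dots,j-1$ and columns $i+1,\dots,j$, and $\pi^-$ is the minor with these row and column sets exchanged.

The conditioning fixes the large primes dividing $\pi_{i,j-1}\pi_{i+1,j}$, and there are at most $6\Xi^2$ of them. Let $p$ be one. Since the shorter intervals are good, $p\nmid\pi_{i+1,j-1}$. The variable $t_k$ occurs in $\pi^+$ only in the corner entry $(i,j)$. So $\pi^+$ is an affine function of $t_k$ with slope $\pm R\pi_{i+1,j-1}\not\equiv0\pmod p$, and $p$ divides $\pi^+$ with probability at most $2/P$. The same holds for $\pi^-$ and $t_{-k}$. If $p$ divides neither, then \eqref{eq:dj} shows that $p\nmid\pi_{i,j}$. Summing over the primes and the at most $\Xi^2$ intervals, all intervals are good except with probability $24\Xi^4/P$.

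Now $\det F=\pi_{1,r}$ and $(F^{-1})_{rr}=\pi_{1,r-1}/\pi_{1,r}$. If $[1,r]$ is good, each large prime has the same exponent in $\den(F)$, in $\det F$ and in $\Phi$. So it does not divide $g$.

The total failure probability is at most $0.05+(4+2\Xi^2+24\Xi^4)/\Xi^5<0.1$.
\end{proof}

\subsection{Ratios of Determinants}

We never compute $\Delta(C)$. We apply Lemma~\ref{lem:toeplitz} twice and let it cancel.

\begin{lemma}\label{lem:ratio}
Let $X,U,V$ be fast matrices of sizes $n\times n$, $n\times r$ and $r\times n$, with $X\equiv I$ and $U\equiv0\pmod2$. Let $Y=X+UV$. Suppose we are given $d\ge1$ with $\|X^{-1}\|,\|Y^{-1}\|\le2^d$ and $rd=\Ot(n)$. Then, with probability at least $0.8$, we can compute $\ln|\det Y/\det X|$ to within $2^{-b}$ in $\Ot(mn)$ time and $\Ot(m)$ space.
\end{lemma}

\begin{proof}
Let $S=I+VX^{-1}U$. Then $\det S=\det Y/\det X$ and $S^{-1}=I-VY^{-1}U$. So $\|S\|,\|S^{-1}\|\le2^{d'}$ for a known $d'=d+\Ot(1)$. The entries of $S$ have the common odd denominator $|\det X|\le2^{\Ot(n)}$.

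For an integer $\Xi$ to be fixed below, take $H$ as in Lemma~\ref{lem:toeplitz}. Let $R,q,q'$ be the least powers of two with
\[
R>2\exp(6000\ln^2\Xi),\qquad q\ge2^{d'+b+4}RHr^2,\qquad q'\ge2^{d'+b+5}qr .
\]
Put $C_1=I+qS$ and $C_2=C_1+q'I$. Their entries have absolute value $2^{O(d'+b+\log r+\log^2\Xi)}$. So a large enough $\Xi=\Ot(n)$ satisfies the hypotheses of Lemma~\ref{lem:toeplitz} for both matrices. Draw Toeplitz matrices $T_1,T_2$ as in that lemma, and let $F_a=C_a+RT_a$ for $a=1,2$.

\emph{Computing the two denominators.} The matrix $F_a$ is the Schur complement of $X$ in the integer matrix
\[
Z_a=\begin{pmatrix}X&-U\\ qV&\bigl(1+q+(a-1)q'\bigr)I+RT_a\end{pmatrix}\equiv I\pmod 2 .
\]
So $(F_a^{-1})_{rr}$ is the last diagonal entry of $Z_a^{-1}$. The first $n$ rows of $Z_a$ have $\Ot(1)$-bit entries, and the last $r$ rows have $\Ot(d)$-bit entries. Fact~\ref{fact:lift} therefore applies with $h=\Ot(n+rd)=\Ot(n)$. A product with $Z_a$ consists of products with the fast matrices $X,U,V,T_a$, together with shifts and additions on $\Ot(n+rd)$ bits in total. So we obtain $\den(F_1)$ and $\den(F_2)$ in $\Ot(mn)$ time and $\Ot(m)$ space.

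\emph{Computing $\det F_1/\det F_2$ exactly.} Since $\Delta(C_1)=\Delta(C_2)$, Lemma~\ref{lem:toeplitz} gives
\[
\frac{\det F_1}{\det F_2}=\frac{g_1}{g_2}\cdot\frac{\den(F_1)}{\den(F_2)} .
\]
All four integers on the right are odd. With probability at least $0.8$, both $|g_a|$ are at most $\exp(3000\ln^2\Xi)$. Now $R$ divides $q$ and $q'$, so $F_1\equiv F_2\equiv I\pmod R$ and the left side is congruent to $1$. Hence
\[
g_1/g_2\equiv\den(F_2)/\den(F_1)\pmod R .
\]
By the choice of $R$, Fact~\ref{fact:rr} recovers $g_1/g_2$, and with it the exact value of $\det F_1/\det F_2$.

\emph{Reading off $\det S$.} Write $F_1=qS(I+E_1)$ and $F_2=q'(I+E_2)$. Since $\|I+RT_a\|\le RHr$,
\[
\|E_1\|\le\frac{2^{d'}RHr}{q}\le\frac{2^{-b-4}}r,\qquad
\|E_2\|\le\frac{RHr+q2^{d'}}{q'}\le\frac{2^{-b-4}}r .
\]
Thus $\bigl|\ln|\det(I+E_a)|\bigr|\le2r\|E_a\|\le2^{-b-3}$. It follows that
\[
\ln\left|\frac{\det F_1}{\det F_2}\right|+r\ln\frac{q'}{q}
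\]
is within $2^{-b-2}$ of $\ln|\det S|$. We evaluate it to within $2^{-b-1}$.
\end{proof}

\subsection{Removing the Condition Number}

Lemma~\ref{lem:ratio} can afford an update of rank $r$ when the condition number is $2^{\Ot(n/r)}$. Algorithm~\ref{alg:det} connects $M^\top M$ to the identity by $O(\log n)$ such updates.

\begin{algorithm}[h]
\caption{Log-Determinant of a Sparse Matrix}\label{alg:det}
\begin{algorithmic}[1]
\Require An integer matrix $M\equiv I\pmod2$, and parameters $\epsilon,\delta$.
\Ensure An approximation to $\ln|\det M|$.
\State Let $J=\lfloor\log_2n\rfloor$ and $X_0=M^\top M$. \Comment{All the $X_j$ are kept implicitly.}
\For{$j=1,\dots,J$}
\State Draw $\Omega_j$ from Fact~\ref{fact:ose} with $k=2^j$ and failure probability $\delta/(2J+2)$.
\State Let $X_j=X_{j-1}+2\Omega_j^\top\Omega_j$.
\EndFor
\State Let $X_{J+1}=I$.
\State For $j=1,\dots,J+1$, estimate $\ln(\det X_j/\det X_{j-1})$ to within $\epsilon/(J+1)$ by the median $\ell_j$ of $O(\log(n/\delta))$ runs of Lemma~\ref{lem:ratio}.
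\State Return $-\frac12\sum_j\ell_j$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
All the $X_j$ are fast, positive definite, and congruent to $I$ modulo $2$. We claim that, with probability at least $1-\delta/2$,
\begin{equation}\label{eq:cond}
\|X_j^{-1}\|\le2^{\Ot(n/2^j)}\qquad\text{for }0\le j\le J,
\end{equation}
with an explicit bound in the exponent.

Let $\mu_1\le\dots\le\mu_n\le2^\gamma$ be the eigenvalues of $X_0$, where $\gamma=2\beta+2\log_2n$. Their product is a positive integer, so $1\le\mu_k^k2^{\gamma n}$. That is,
\[
\mu_k\ge2^{-\gamma n/k}.
\]
This proves \eqref{eq:cond} for $j=0$. For $j\ge1$, let $k=2^j$ and let $\mathcal E$ be the span of the first $k$ eigenvectors of $X_0$. Assume that the guarantee of Fact~\ref{fact:ose} holds for $\Omega_j$ and $\mathcal E$. Let $\theta=\sqrt{\nnz(\Omega_j)}\ge\max(1,\|\Omega_j\|)$. Write a unit vector as $x=x'+x''$, with $x'\in\mathcal E$ and $x''\perp\mathcal E$. If $\|x''\|\ge1/(8\theta)$, then $x^\top X_0x\ge\mu_k/(64\theta^2)$. Otherwise,
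\[
\|\Omega_jx\|\ge\frac12\cdot\frac78-\frac18\ge\frac14 .
\]
Since $X_j\succeq X_0+2\Omega_j^\top\Omega_j$, its smallest eigenvalue is at least $\min(\mu_k/(64\theta^2),1/8)$. This proves \eqref{eq:cond}.

For $1\le j\le J$, apply Lemma~\ref{lem:ratio} with $X=X_{j-1}$, $U=2\Omega_j^\top$ and $V=\Omega_j$. Here $r=\Ot(2^j)$ and $d=\Ot(n/2^j)$. For the last step, take $X=X_J$, $U=I-X_J$ and $V=I$. Here $r=n$ and $d=\Ot(1)$. In every case $U\equiv0\pmod2$ and $rd=\Ot(n)$, so each run takes $\Ot(mn)$ time and $\Ot(m)$ space. All the medians are accurate except with probability $\delta/2$. The exact logarithms sum to $-\ln\det X_0=-2\ln|\det M|$, which completes the proof.
\end{proof}

\begin{corollary}\label{cor:query}
A $b$-bit potential query for a $\beta$-bit matrix can be answered with probability at least $1-\delta$ in $\Ot(mn)$ bit operations and $\Ot(m)$ space.
\end{corollary}

\begin{proof}
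Let $t=\lceil\beta+2b+\log_2n\rceil+5$. Choose an odd integer $a$ and an even integer $a'$ such that $z'=(a+ia')/2^t$ is within $2^{1-t}$ of the query point $z$. If $z$ is at least $2^{-b}$ from the spectrum, then $|u(z)-u(z')|\le2n2^{b}2^{1-t}\le2^{-b-3}$.

Write $D=D_1D_2$, where the diagonal entries of $D_1$ are odd and those of $D_2$ are powers of two. Let
\[
M'=2^tD_1(z'I-A)=(a+ia')D_1-2^tD_2^{-1}B,\qquad
M=\begin{pmatrix}\Re M'&-\Im M'\\ \Im M'&\Re M'\end{pmatrix}.
\]
Since $t>\beta$, the matrix $M$ is integral and congruent to $I$ modulo $2$. It has $O(m)$ nonzero entries of $O(t)$ bits, and
\[
u(z')=\tfrac12\ln\det M-nt\ln2-\ln\det D_1 .
\]
Now apply Theorem~\ref{thm:det}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Run Algorithm~\ref{alg:recover} and answer its queries by Corollary~\ref{cor:query}. By Lemma~\ref{lem:recover}, a successful run makes $\Ot(K)\le\Ot(n)$ queries. So we can make the probability of any wrong answer at most $\delta/2$ at a polylogarithmic cost.
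\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Run only the loop of Algorithm~\ref{alg:recover}, and prune $\mathcal A$ after each round. The proof of Lemma~\ref{lem:recover} shows two things about a round at scale $\rho$. Each eigenvalue within $2\rho$ of the old set $\mathcal A$ is within $\rho$ of the new one, and each new point is within $\rho$ of an eigenvalue.

To find one eigenvalue, keep a single point of $\mathcal A$. Then $\mathcal A$ is never empty, and we make $\Ot(1)$ queries in total.

For the spectral radius, let $r_\rho=\max_{x\in\mathcal A}|x|$ and keep the points with $|x|\ge r_\rho-2\rho$. There are $O(1/\rho)$ of them. Fix an eigenvalue $\lambda$ of largest modulus. By induction, before pruning some $x\in\mathcal A$ is within $\rho$ of $\lambda$. So $|\lambda|-\rho\le|x|\le r_\rho\le|\lambda|+\rho$, and $x$ is kept. We return the last $r_\rho$, after $\Ot(1/\epsilon)$ queries. The same argument works with the real part in place of the modulus.
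\end{proof}

\section{High Accuracy Methods for Real Spectra}\label{sec:real}

When the spectrum is real, the potential is smooth on a logarithmic scale along every vertical line. We exploit this through a form of Coulson's integral \cite{Coulson}. For real $t$, the identity $\int_0^\infty\ln(1+t^2/y^2)\,dy=\pi|t|$ becomes, with $y=e^v$,
\begin{equation}\label{eq:coulson}
\pi|t|=\int_{-\infty}^\infty g_t(v)\,dv,\qquad g_t(v)=e^v\ln(1+t^2e^{-2v}).
\end{equation}
For real $x$, the sum of these integrands over the spectrum is given by the potential:
\begin{equation}\label{eq:sumg}
\sum_jg_{\lambda_j-x}(v)=2e^v\bigl(u(x+ie^v)-nv\bigr).
\end{equation}

\begin{fact}[Trapezoidal rule, {\cite[Theorem 5.1]{TW}}]\label{fact:trap}
Let $g$ be analytic in the strip $|\Im v|<a$ and tend to $0$ uniformly there as $|v|\to\infty$. Suppose that $\int_\R|g(v+iy)|\,dv\le\Gamma$ for all $|y|<a$. Then for every $N>0$,
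\[
\Bigl|\frac1N\sum_{l\in\Z}g(l/N)-\int_\R g(v)\,dv\Bigr|\le\frac{2\Gamma}{e^{2\pi aN}-1}.
\]
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
(a) Let $|t|\le3$. For $|\Im v|<\pi/4$, the number $\zeta=t^2e^{-2v}$ has nonnegative real part, so $g_t$ is analytic in this strip. In the right half-plane, $|1+\zeta|\ge(1+|\zeta|)/\sqrt2$. Integrating along a ray gives $|\Log(1+\zeta)|\le\sqrt2\ln(1+|\zeta|)$. Hence $|g_t(v)|\le\sqrt2\,g_t(\Re v)$. On the real line, $g_t(v)=O(e^{-|v|/2})$. So Fact~\ref{fact:trap} applies with $\Gamma=O(1)$, and truncating the sum gives
\[
\Bigl|\pi|t|-\frac1N\sum_{|l|\le N^2}g_t(l/N)\Bigr|=O(e^{-N/2}).
\]
Take $N=\lceil C_0\ln(n/\epsilon)\rceil$ for a large constant $C_0$, and sum over $t=\lambda_j-x$. By \eqref{eq:sumg}, the sum $E(x)=\sum_j|\lambda_j-x|$ is determined to within $\epsilon/2$ by $2N^2+1$ values of $u$. The points are at least $e^{-N}$ from the real line, and both the points and the coefficients have size $O(e^N)$. So queries with $b=O(N)$ suffice, and Corollary~\ref{cor:query} gives the claim.

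(b) Consider
\[
\frac n2+\frac{E(x+\epsilon)-E(x)}{2\epsilon}=\sum_j\left(\frac12+\frac{|\lambda_j-x-\epsilon|-|\lambda_j-x|}{2\epsilon}\right).
\]
The $j$-th term is $1$ if $\lambda_j\le x$, is $0$ if $\lambda_j\ge x+\epsilon$, and lies in $[0,1]$ otherwise. So the sum lies between the two counts in the statement. We compute it to within $1/4$ using (a), and round to the nearest integer. The result also lies between the two counts.

(c) Maintain $x_-<x_+$ with $x_-<\lambda_k\le x_++\epsilon$, starting from $x_-=-2$ and $x_+=1$. Apply (b) at the midpoint $x$. If the answer is at least $k$, then $\lambda_k\le x+\epsilon$, and we set $x_+=x$. Otherwise $\lambda_k>x$, and we set $x_-=x$. After $O(\log(1/\epsilon))$ steps we have $x_+-x_-\le\epsilon$, and we return $x_+$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABM} J.~Abbott, M.~Bronstein, and T.~Mulders. Fast deterministic computation of determinants of dense matrices. In \emph{ISSAC}, 1999.

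\bibitem{AHRVW} B.~Ancona, M.~Henzinger, L.~Roditty, V.~Vassilevska Williams, and N.~Wein. Algorithms and hardness for diameter in dynamic graphs. In \emph{ICALP}, 2019.

\bibitem{BGKS} J.~Banks, J.~Garza-Vargas, A.~Kulkarni, and N.~Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. In \emph{FOCS}, 2020. arXiv:1912.08805.

\bibitem{BKM} V.~Braverman, A.~Krishnan, and C.~Musco. Sublinear time spectral density estimation. In \emph{STOC}, 2022. arXiv:2104.03461.

\bibitem{CTU} T.~Chen, T.~Trogdon, and S.~Ubaru. Analysis of stochastic Lanczos quadrature for spectrum approximation. In \emph{ICML}, 2021.

\bibitem{CKSV} D.~Cohen-Steiner, W.~Kong, C.~Sohler, and G.~Valiant. Approximating the spectrum of a graph. In \emph{KDD}, 2018.

\bibitem{Coulson} C.~A. Coulson. On the calculation of the energy in unsaturated hydrocarbon molecules. \emph{Proc. Cambridge Philos. Soc.}, 36, 1940.

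\bibitem{CHK} M.~Cygan, M.~Hajiaghayi, and S.~Khuller. LP rounding for $k$-centers with non-uniform hard capacities. In \emph{FOCS}, 2012.

\bibitem{DKRS} P.~Dey, R.~Kannan, N.~Ryder, and N.~Srivastava. Bit complexity of Jordan normal form and spectral factorization. arXiv:2109.13956, 2021.

\bibitem{Dixon} J.~D. Dixon. Exact solution of linear equations using $p$-adic expansions. \emph{Numer. Math.}, 40, 1982.

\bibitem{EGGSV} W.~Eberly, M.~Giesbrecht, P.~Giorgi, A.~Storjohann, and G.~Villard. Faster inversion and other black box matrix computations using efficient block projections. In \emph{ISSAC}, 2007.

\bibitem{EGV} W.~Eberly, M.~Giesbrecht, and G.~Villard. On computing the determinant and Smith form of an integer matrix. In \emph{FOCS}, 2000.

\bibitem{GG} J.~von zur Gathen and J.~Gerhard. \emph{Modern Computer Algebra}. Cambridge University Press, third edition, 2013.

\bibitem{IP} R.~Imbach and V.~Y. Pan. Accelerated subdivision for clustering roots of polynomials given by evaluation oracles. arXiv:2206.08622, 2022.

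\bibitem{JKMSS} Y.~Jin, I.~Karmarkar, C.~Musco, A.~Sidford, and A.~V. Singh. Faster spectral density estimation and sparsification in the nuclear norm. In \emph{COLT}, 2024.

\bibitem{KV} E.~Kaltofen and G.~Villard. On the complexity of computing determinants. \emph{Comput. Complexity}, 13, 2004.

\bibitem{Kelner} J.~A. Kelner. Solving linear systems in $\widetilde O(mn\log\frac\kappa\epsilon)$ bit operations. arXiv:2609.38101, 2026.

\bibitem{LLY} R.-H. Li, M.~Liao, and Y.~Yang. Classical and quantum spectral density estimation under local graph access. arXiv:2608.22769, 2026.

\bibitem{MMSUW} C.~Musco, C.~Musco, R.~Shah, J.~Urschel, and N.~West. Spectral density estimation for normal matrices. arXiv:2605.31430, 2026.

\bibitem{NN} J.~Nelson and H.~L. Nguyen. OSNAP: Faster numerical linear algebra algorithms via sparser subspace embeddings. In \emph{FOCS}, 2013.

\bibitem{Pan88} V.~Y. Pan. Computing the determinant and the characteristic polynomial of a matrix via solving linear systems of equations. \emph{Inform. Process. Lett.}, 28, 1988.

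\bibitem{PanSchur} V.~Y. Pan et al. Schur aggregation for linear systems and determinants. \emph{Theoret. Comput. Sci.}, 409, 2008.

\bibitem{PV} R.~Peng and S.~Vempala. Solving sparse linear systems faster than matrix multiplication. In \emph{SODA}, 2021.

\bibitem{Storjohann} A.~Storjohann. The shifted number system for fast linear algebra on integer matrices. \emph{J. Complexity}, 21, 2005.

\bibitem{TW} L.~N. Trefethen and J.~A.~C. Weideman. The exponentially convergent trapezoidal rule. \emph{SIAM Review}, 56, 2014.

\end{thebibliography}

\appendix

\section{Proof of Fact~\ref{fact:flux}}\label{app:flux}

Define
\[
\alpha_l=-\frac1N\sum_{\substack{1\le k<N\\ k\text{ odd}}}2^{1-k}\sin\frac{\pi kl}{N}.
\]
Then $\sum_l\alpha_l=0$ and $\sum_l|\alpha_l|\le2\cdot\frac43\le3$. For $|\mu|\ge2$, the change in argument is
\begin{equation}\label{eq:angle}
\Im\Bigl[\Log\Bigl(1-\frac1{2\mu}\Bigr)-\Log\Bigl(1+\frac1{2\mu}\Bigr)\Bigr]=-\sum_{k\text{ odd}}2^{1-k}\,\frac{\Im\mu^{-k}}k .
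\end{equation}
On the unit circle we have the Fourier expansion
\[
\ln|e^{i\varphi}-\mu|=\ln|\mu|+\sum_{k\ge1}\frac{\sin(k\varphi)\Im\mu^{-k}-\cos(k\varphi)\Re\mu^{-k}}k .
\]
Apply the weights $\alpha_l$ to this expansion. By discrete orthogonality on $2N$ equally spaced points, the terms with $k<N$ give exactly the terms with $k<N$ in \eqref{eq:angle}. The remaining terms of the expansion sum to at most $2^{1-N}$ in absolute value, so they contribute at most $3\cdot2^{1-N}$. The remaining terms of \eqref{eq:angle} contribute at most $2^{1-N}$. The total error is at most $8\cdot2^{-N}$. \qed

\section{Conditional Optimality of Theorem~\ref{thm:det}}\label{app:lower}

The $k$-cycle hypothesis \cite{AHRVW} states that for each $c>0$ there is a $k$ such that no randomized algorithm detects a $k$-cycle in an $m$-edge directed graph in $O(m^{2-c})$ time. We show that it rules out time $n^{2-c}\poly(\beta,\log(n/\epsilon))$ in Theorem~\ref{thm:det}, even for matrices with $O(n)$ nonzeros. The argument uses the standard relation between determinants and closed walks.

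Given a graph with $m$ edges, add or delete isolated vertices so that it has $n=2m$ vertices. Color the vertices at random by $\Z/k\Z$, and keep only the edges that go from a color to the next one. A given $k$-cycle survives with probability at least $k^{-k}$. In the remaining graph, no closed walk is shorter than $k$, and every closed walk of length $k$ is a cycle.

Let $W$ be the adjacency matrix of this graph, let $z=8n^{k+1}+1$, and let $M=zI-2W$. Then $M\equiv I\pmod2$ and
\[
n\ln z-\ln\det M=\sum_{j\ge k}\Bigl(\frac2z\Bigr)^j\frac{\tr(W^j)}j .
\]
If a $k$-cycle remains, the right side is at least $(2/z)^k$. Otherwise it is at most $\sum_{j>k}(2n/z)^j\le\frac12(2/z)^k$. So one log-determinant, with $\beta$ and $\log(1/\epsilon)$ both $O(k^2\log n)$, distinguishes the two cases. Repeating the coloring $O(k^k)$ times detects a $k$-cycle with constant probability.

\end{document}
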